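\documentclass[a4paper,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=black]{hyperref}

\newcommand{\BQ}{\mathbb Q}\newcommand{\BZ}{\mathbb Z}\newcommand{\BR}{\mathbb R}
\newcommand{\BS}{\mathbb S}\newcommand{\BD}{\mathbb D}\newcommand{\BT}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\Qp}{\BQ_p}\newcommand{\Zp}{\BZ_p}
\newcommand{\CE}{\mathcal E}\newcommand{\CW}{\mathcal W}\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}\newcommand{\CS}{\mathcal S}\newcommand{\CG}{\mathcal G}
\newcommand{\fp}{\mathfrak p}\newcommand{\fX}{\mathfrak X}
\newcommand{\Res}{\operatorname{Res}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Xtri}{X_{\mathrm{tri}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
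\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Componentwise Properness of the Cuspidal Hilbert Eigenvariety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be a prime that splits completely in a totally real field $F$. We prove that every weight which is $p$-adically integral at no prime above $p$ has a neighbourhood over which all connected components of the cuspidal Hilbert eigenvariety are finite. Thus all finite slope eigenforms of such a weight deform over a single neighbourhood, independent of the slope. No hypothesis on the residual representation is needed, and classical weights with wild nebentypus are included. For arbitrary $F$ and $p$, on the residually irreducible locus, and for trianguline varieties of $G_{\Qp}$ of any rank, we prove the same finiteness locally on the Galois deformation space. The main tool is a degree attached to crystalline periods, which is comparable to the slope and whose class in the $p$-adic solenoid depends continuously on the Galois representation.
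\end{abstract}

\keywords{Hilbert eigenvarieties, properness, Coleman families, trianguline representations, $p$-adic exponents}
\subjclass[2020]{Primary 11F33; Secondary 11F41, 11F80, 12H25}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection{Background}
The weight map of the eigencurve of Coleman and Mazur \cite{CM} has infinite degree, so it is not proper. Buzzard and Calegari \cite{BuCa} therefore studied a valuative criterion, which asks that maps from a punctured disc extend. Diao and Liu \cite{DL} verified it for the eigencurve. For the cuspidal Hilbert eigenvariety of Andreatta, Iovita and Pilloni \cite{AIP}, Zhu \cite{Zhu} verified it under a condition on Sen weights, and unconditionally when there is one prime above $p$.

Properness in the usual sense can still hold for each connected component, locally on weight space. This is much stronger than the valuative criterion. It says that the slope stays bounded along every connected family over a small open set of weights, whatever the shape of the family. It also says that the size of a finite family through an eigenform does not shrink as the slope $h$ grows. For comparison, Wan's radius \cite{Wan} for families of constant slope is $p^{-O(h^2)}$.

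Near the boundary of weight space, such a decomposition is the geometric part of the halo conjecture. It was obtained there by Buzzard--Kilford \cite{BK}, Liu--Wan--Xiao \cite{LWX} and Diao--Yao \cite{DY} over $\BQ$, and by Ren--Zhao \cite{RZ} for Hilbert modular forms at odd totally split primes. Further inside, the ghost theorem of Liu--Truong--Xiao--Zhao \cite{LTXZ} determines the slopes for $F=\BQ$, $p\ge11$ and residual representations that are reducible and very generic at $p$. In this paper we prove the decomposition near every weight outside an explicit nowhere dense set.

\subsection{Main result}
Let $F$ be totally real and let $\CE\to\CW$ be the cuspidal Hilbert eigenvariety of tame level $N\geq4$. The space $\CW$ parametrizes characters $(\nu,\nu_0)$ of $(\CO_F\otimes\Zp)^\times\times\Zp^\times$. Put $\kappa=\nu^2\cdot(\nu_0\circ\mathrm{Norm})$, with components $\kappa_\fp$ for $\fp\mid p$.

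For a finite extension $K/\Qp$, let $U_K$ be the intersection of $1+2p\Zp$ with the image of wild inertia under the cyclotomic character. It equals $1+2p\Zp$ if $K$ is unramified.

\begin{definition}
A continuous character of $\CO_K^\times$ is \emph{regular} if its restriction to $U_K$ is not of the form $x\mapsto x^k$ with $k\in\Zp$. A point of $\CW$ is \emph{regular} if every $\kappa_\fp$ is regular at that point.
\end{definition}

The non-regular characters of $\Zp^\times$ form finitely many copies of $\Zp$. In particular, $x^k\psi$ is regular for every finite order character $\psi$ that is non-trivial on $1+2p\Zp$.

\begin{theorem}\label{thm:A}
Suppose that $p$ splits completely in $F$. Every regular point of $\CW$ has an affinoid neighbourhood $\Omega$ such that each connected component of $\CE\times_\CW\Omega$ is finite over $\Omega$.
\end{theorem}

For other primes and in higher rank we localize on the deformation space as well.

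\begin{theorem}\label{thm:B}
\begin{enumerate}
\item Let $F$ and $p$ be arbitrary. Let $\bar\rho$ be an absolutely irreducible residual representation, $\fX_{\bar\rho}$ its space of deformations unramified outside $Np\infty$, and $\CE_{\bar\rho}$ the corresponding part of $\CE$. Every point of $\fX_{\bar\rho}\times\CW$ of regular weight has an affinoid neighbourhood $U$ such that each connected component of its preimage in $\CE_{\bar\rho}$ is finite over $U$.
\item Let $\bar r$ be an $n$-dimensional residual representation of $G_{\Qp}$, and let $\CW_n$ be the space of characters $(\eta_1,\dots,\eta_n)$ of $(\Zp^\times)^n$. The same conclusion holds for the trianguline variety $\Xtri(\bar r)\to\fX^\square_{\bar r}\times\CW_n$ of \cite{BHS}, at every point where $(\eta_1\cdots\eta_i)^{-1}\prod_{j\in I}\eta_j$ is regular for all $i$ and all $I\ne\{1,\dots,i\}$ of cardinality $i$.
\end{enumerate}
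\end{theorem}

Points are Berkovich points, so these neighbourhoods form admissible coverings.

\begin{remark}
The halo and ghost theorems also compute or estimate the slopes, which we do not do. On the other hand, Theorem~\ref{thm:A} needs neither proximity to the boundary nor a residual hypothesis. The trianguline variety is by construction closed in the product of $\fX^\square_{\bar r}\times\CW_n$ with $\Gm^n$. The content of Theorem~\ref{thm:B} is that its local components cannot escape to infinity in $\Gm^n$.

Both theorems give the valuative criterion wherever they apply. They say nothing at non-regular weights, which include the classical weights of level prime to $p$, so they do not contain \cite[Theorem~8.1]{Zhu}. We do not know whether Theorem~\ref{thm:A} holds when $p$ is not totally split.
\end{remark}

\subsection{Degrees of crystalline periods}
A crystalline period of a Galois representation is a $\Gamma$-invariant Frobenius eigenvector $e$ in its $(\varphi,\Gamma)$-module, which is a vector bundle on an annulus. For two fixed radii $r_1<r_2$, define
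\[
\deg e=\frac{\log|e|_{r_2}-\log|e|_{r_1}}{\log r_2-\log r_1}\in\BR .
\]
This number is bounded above and below by increasing linear functions of the slope. Consider the $p$-adic solenoid
\[
\BS=(\BR\times\Zp)/\BZ(1,-1),
\]
a compact group into which $\BR$ injects by $m\mapsto[m,0]$. We prove that, at regular weights, $[\deg e,0]$ is a continuous function of the Galois representation, and that this function extends to the closure of the trianguline locus (Theorem~\ref{thm:theta}). This is a congruence of Kummer type: the degrees of two nearby trianguline representations differ by almost exactly a multiple of a large power of $p$. On a connected family the degree is a continuous real function, and Theorem~\ref{thm:B} follows.

\subsection{Ideas of the proof: the general case}
Let $\gamma$ generate an open subgroup of $\Gamma$. For a regular character we find a thin annulus on which $\gamma-1$ acts invertibly on the associated module of rank one. On this annulus the line spanned by $e$ is a $\gamma$-equivariant direct summand. The key point is that the projector is bounded independently of the slope, because any two norms on a line are proportional. Hence $e$ is a monomial times a bounded section. Bounded sections have limits as the slope tends to infinity, and the exponent of the monomial has a limit in $\Zp$.

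This is an analogue, for difference equations in families, of the Dwork--Robba decomposition \cite{DR} and of the exponents of Robba and Christol--Mebkhout \cite{ChM}; see \cite{Ked}. We prove what we need directly.

\subsection{The case of a totally split prime}
To remove the localization on the deformation space, we must show that a family cannot wind indefinitely around $\BS$. Such a family would pass arbitrarily close to limit points of exponent $0$. For two-dimensional representations of $G_{\Qp}$, an Euler characteristic count shows that at such a point either the representation or its dual has an actual period. Both can happen only at ordinary points, and ordinarity is an open and closed condition. This gives a barrier that no connected family crosses (Theorem~\ref{thm:Qp}).

\subsection{Structure of the paper}
Section~\ref{sec:fam} collects facts on $(\varphi,\Gamma)$-modules. Section~\ref{sec:acyclic} constructs the annuli, and Section~\ref{sec:deg} proves the continuity of the degree. Section~\ref{sec:Qp} treats $G_{\Qp}$ in dimension two. Section~\ref{sec:global} places the Galois representations on $\CE$ in an affinoid family, and Section~\ref{sec:proof} deduces the main theorems.

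\medskip
\noindent\textbf{Notation and conventions.}
Rigid spaces are over a sufficiently large finite extension $L/\Qp$ with uniformizer $\varpi$, and are viewed as Berkovich spaces. A point is \emph{rigid} if its residue field is finite over $L$. The letter $C$ denotes a complete valued extension of $L$, which we enlarge freely. We write $[a,b]$ for the annulus $a\le|T|\le b$, and $|\cdot|_r$ for the Gauss norm of radius $r$. Closed annuli have $a<b$ in $p^{\BQ}$.

\section{Families of $p$-adic representations}\label{sec:fam}

\subsection{Robba rings and $(\varphi,\Gamma_K)$-modules}
We follow \cite{KPX}. Let $K/\Qp$ be finite with residue degree $f$, and let $\chi\colon\Gamma_K\to\Zp^\times$ be the cyclotomic character. Fix $\gamma\in\Gamma_K$ such that $\chi(\gamma)$ topologically generates $U_K$. Let $f'$ be the residue degree of $K(\mu_{p^\infty})$, and put $q=p^{f'}$ and $\Phi=\varphi^{f'}$.

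The Robba ring of $K$ with coefficients in $L$ is a product of $f'$ Robba rings in a variable $T$. We call these its \emph{factors}. They are permuted cyclically by $\varphi$ and are stable under $\gamma$ and $\Phi$. Each is finite \'etale over the Robba ring of $\Qp$, whose variable we call $\pi$. Put $t=\log(1+\pi)$ and $u=\gamma(T)/T$. For $r$ close to $1$,
\[
|u-1|_r<1,\qquad |\gamma g|_r=|g|_r=|\Phi g|_{r^{1/q}},\qquad
\nabla:=\lim_{k\to\infty}\frac{\gamma^{p^k}-1}{\log\chi(\gamma^{p^k})}=t\frac{d}{dt},
\]
and $dt/dT$ is a unit.

Let $V$ be a family of $n$-dimensional representations of $G_K$ on an affinoid $Y$, and let $D=D^\dagger_{\mathrm{rig}}(V)$ \cite[Theorem~2.2.17]{KPX}. A character $\eta\colon\CO_K^\times\to\CO(Y)^\times$, extended trivially on a uniformizer, is a Galois character; we write $D(\eta)$ for its module. Choose $r_0<1$ so that the above formulas hold for $r\geq r_0$, and so that the finitely many families under discussion are defined over $[r_0,1)$.

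We usually work on one factor. For $y\in Y(C)$, we write $D_y^A$ for the sections of $D_y$ on an annulus $A$. Over the product of $Y$ with a large closed annulus, we realize $D$ as a direct summand of a free module, and let $v_1,\dots,v_M$ be the projections of the basis vectors. This defines norms $|\cdot|_r$ on all the $D_y$, and we do the same for $D^\vee$ and $D(\eta)$. The maps $\gamma^{\pm1}$, the linearization of $\Phi$ and its inverse are bounded uniformly in $y$. The norm on $D_y^\vee$ is uniformly equivalent to the dual norm. For a section $v\ne0$, the function $\log|v|_r$ is convex in $\log r$, with integer slopes.

\subsection{Degrees and slopes}
A section $e$ with $\Phi e=\beta e$, $\beta\in C^\times$, extends to $[r_0,1)$ as soon as it is defined on an annulus meeting its own Frobenius pullback in an annulus. Indeed, one extends outwards by $\beta^{-1}\Phi$ and inwards by $\beta\psi^{f'}$, where $\psi$ is the usual left inverse of $\varphi$.

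Fix $r_1<r_2$ with $r_1^q\ge r_0$, and define $\deg$ as in the introduction.

\begin{lemma}\label{lem:slope}
There are constants $c_0,c_1,c_2>0$ such that, for every $y\in Y(C)$ and every non-zero section $e$ of $D_y$ with $\Phi e=\beta e$,
\[
-c_1\log|\beta|-c_0\ \le\ \deg e\ \le\ -c_2\log|\beta|+c_0 .
\]
\end{lemma}

\begin{proof}
We have $\log|e|_{r^{1/q}}-\log|e|_r=-\log|\beta|+O(1)$ for $r=r_1^q$ and for $r=r_2$. By convexity, $\deg e$ lies between the mean slopes of $\log|e|_r$ on $[r_1^q,r_1]$ and on $[r_2,r_2^{1/q}]$.
\end{proof}

\subsection{The Herr complex on a closed annulus}\label{sec:herr}
Let $K=\Qp$, and let $\Delta$ be the torsion subgroup of $\Gamma=\Gamma_{\Qp}$. For $A'=[a,b]$, put $A''=\varphi(A'):=[a^{1/p},b^{1/p}]$ and $B=[a,b^{1/p}]$. For $(y,\alpha)\in(Y\times\Gm)(C)$, let $\mathcal C_{y,\alpha}$ be the total complex of $\gamma-1$ acting on
\[
(D_y^{B})^\Delta\longrightarrow(D_y^{A''})^\Delta,\qquad v\longmapsto\varphi(v|_{A'})-\alpha v|_{A''}.
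\]

\begin{lemma}\label{lem:herr}
If $r_0$ is close enough to $1$ and $a\geq r_0$, then $\mathcal C_{y,\alpha}$ has finite-dimensional cohomology and Euler characteristic $-n$. The locus where $H^0(\mathcal C_{y,\alpha})\ne0$ is Zariski closed in $Y\times\Gm$.
\end{lemma}

\begin{proof}
Over an affinoid of $Y\times\Gm$, the corresponding complex computes $(\varphi,\Gamma)$-cohomology (\cite[Proposition~3.8]{Bel}, \cite[Proposition~4.9]{Zhu}). So it receives a quasi-isomorphism from a bounded complex of finite projective modules of Euler characteristic $-n$ \cite[Theorem~4.4.5]{KPX}. The cone is a bounded exact complex of Banach modules with property (Pr), hence is contractible. The quasi-isomorphism is therefore a continuous homotopy equivalence, and survives completed base change to $C$.
\end{proof}

\section{Acyclic annuli}\label{sec:acyclic}

\subsection{The setup and goal}
Let $\Omega$ be an affinoid with characters $\eta_2,\dots,\eta_n\colon\CO_K^\times\to\CO(\Omega)^\times$.

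\begin{definition}
An annulus $A=[a,b]$ in one factor, with $a^q\ge r_0$, is \emph{acyclic over $\Omega$} if $t$ is invertible on $A$ and there is a constant $c$ with the following property. For every rigid $w\in\Omega$ and every $\eta\in\{\eta_j^{\pm1}\}$, the operator $\gamma-1$ is bijective on $D(\eta)_w^A$, and $|v|_r\le c|\gamma v-v|_r$ for all sections $v$ and all $a\le r\le b$.
\end{definition}

\begin{proposition}\label{prop:acyclic}
Suppose that $n=2$ or $K=\Qp$, and that all $\eta_j$ are regular at $w\in\Omega$. However close $r_0$ is to $1$, some annulus $A$ is acyclic over an affinoid neighbourhood of $w$. If $K=\Qp$, we may arrange that $\varphi(A)$ is acyclic as well.
\end{proposition}

\subsection{Invariant sections on generic discs}
A \emph{generic disc of radius $r$} over $C$ is a disc $|T-z|<r$, where $z$ lies in a complete algebraically closed extension of $C$ and induces the norm $|\cdot|_r$ on $C[T]$. It is stable under $\gamma$.

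\begin{lemma}\label{lem:generic}
Let $\eta$ be the specialization of some $\eta_j$ at a point of $\Omega(C)$. Suppose that $D(\eta)$ has a $\gamma$-invariant generator on every generic disc of radius $r$, in every factor. Then $\eta$ is not regular.
\end{lemma}

\begin{proof}
We first descend to $\Qp$. The tensor induction of $\eta$ to $G_{\Qp}$ is its composite with the transfer, which corresponds to $\eta|_{\Qp^\times}$. Since $D^\dagger_{\mathrm{rig}}$ is a tensor functor, the module of this character is the norm of $D(\eta)$ along the finite \'etale algebra $D^\dagger_{\mathrm{rig}}(\mathrm{Ind}_K^{\Qp}1)$. This algebra is a product of $\Gamma_{\Qp}$-conjugates of our factors, and the preimage of a generic disc is a finite union of generic discs. Taking norms of the invariant generators, we obtain a generic disc $\BD$ in the variable $\pi$, with centre $z$ and radius $r'$ say, and a unit $g$ on $\BD$ with
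\[
\gamma g=\eta(\chi(\gamma))^{-1}g .
\]
Hence $\nabla g=kg$ for some $k\in C$. It suffices to prove $k\in\Zp$. In that case $(t/t(z))^k$ converges on $\BD$ and is proportional to $g$, so $\eta(\chi(\gamma))=\chi(\gamma)^{-k}$.

The logarithm $t$ maps $\BD$ onto the disc $\BD'$ given by $|t-t(z)|<|t(z)|$. This is a Galois covering with group $\mu=\{\zeta\in\mu_{p^\infty}:|\zeta-1|<r'\}$, acting by multiplication on $1+\pi$. The norm of $g$ is a unit on $\BD'$ whose Taylor series is proportional to $(t/t(z))^{k\#\mu}$. So all $\binom{k\#\mu}{j}$ are integral, which forces $k\#\mu\in\Zp$. Thus $k\in\Qp$.

Since $\mu$ commutes with $\nabla$, it acts on $g$ through a character. So $g=(1+\pi)^ig_1(t)$, with $i\in\BZ$ and $g_1$ a unit on $\BD'$. A unit on $\BD'$ satisfies $|tg_1'/g_1|\le1$, that is, $|k-it|\le1$ on all of $\BD'$. This gives $|it(z)|\le1$, and then $|k|\le1$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:acyclic}}
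Define divided differences, on functions and on sections, by
\[
\partial_0v=v,\qquad \partial_jv=\frac{(\gamma-1)\partial_{j-1}v}{\gamma^jT-T}.
\]
These are Newton's divided differences at the nodes $T,\gamma T,\dots,\gamma^jT$. For $k\in\BZ$, the function $\partial_jT^k$ is a Laurent polynomial in the nodes with integer coefficients, homogeneous of degree $k-j$. Together with the Leibniz rule, this gives, for a function $g$ and a section $v$,
\begin{equation}\label{eq:leibniz}
|\partial_jg|_r\le r^{-j}|g|_r,\qquad \partial_j(gv)=\sum_{i=0}^j\gamma^i(\partial_{j-i}g)\,\partial_iv .
\end{equation}

For each $\eta\in\{\eta_j^{\pm1}\}$ and each factor, choose a section $v$ of $D(\eta)$ on a fixed closed annulus which is non-zero at $w$. Write $\partial_jv=a_jv$, with $a_j$ meromorphic and $a_0=1$. Let $C$ be the completed residue field of $w$. Choose $r$ outside the countable set of radii of the zeros and poles of $t$, the $\gamma^iT-\gamma^jT$, the sections $v_w$ and the non-zero $a_{j,w}$.

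Suppose first that $|a_{j,w}|_r\le r^{-j}$ for all $j$. On a generic disc with centre $z$, put $z_i=(\gamma^iT)(z)$. The $z_i$ are distinct and lie in a smaller closed disc. So the Newton series
\[
g(T)=\sum_{j\geq0} a_{j,w}(z)\prod_{i<j}(T-z_i)
\]
converges and satisfies $|g-1|<1$. It takes the value $(\gamma^iv/v)(z)$ at $z_i$. Hence $\gamma g/g$ and $\gamma v/v$ agree at every $z_i$, and so everywhere. Thus $g^{-1}v$ is an invariant generator of $D(\eta)_w$, and its dual is an invariant generator of $D(\eta^{-1})_w$.

By Lemma~\ref{lem:generic}, for each $j$ there is a factor on which this happens neither for $\eta_j$ nor for $\eta_j^{-1}$. There is only one $j$ or only one factor, so one factor works for all the characters. Fix it, and for each $\eta$ let $j\ge1$ be minimal with $|a_{j,w}|_r>r^{-j}$. By compactness there are a thin annulus $A$ around the radius $r$, an affinoid neighbourhood $\Omega'$ of $w$, and $\epsilon<1$, such that on $\Omega'\times A$:
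\begin{itemize}
\item $v$ is a generator;
\item $t$, $a_j$ and the differences of the nodes $T,\dots,\gamma^jT$ are invertible;
\item $|a_iT^i|\le\epsilon|a_jT^j|$ for all $i<j$.
\end{itemize}
By \eqref{eq:leibniz}, $\partial_j(gv)=a_j(\gamma^jg+Eg)v$, where the operator $E$ has norm at most $\epsilon$ for every Gauss norm on $A$. So $\partial_j$ is bijective, with uniformly bounded inverse. By construction $\gamma-1$ is a right factor of $\partial_j$ and, up to a unit, a left factor. Hence $\gamma-1$ is bijective, with inverse $\partial_{j-1}\partial_j^{-1}(\gamma^jT-T)^{-1}$, and $A$ is acyclic over $\Omega'$.

If $K=\Qp$, we run the argument at $r$ and $r^{1/p}$ simultaneously. \qed

\section{Continuity of the degree}\label{sec:deg}

\subsection{The setup and goal}
In this section $K$ and $n$ are arbitrary. Let $V$ be a family on an affinoid $Y$, let $\eta_2,\dots,\eta_n\colon\CO_K^\times\to\CO(Y)^\times$ be characters, and let $A=[a,b]$ be acyclic over $Y$. Write $A^\circ$ for the open annulus, and take $a<r_1<r_2<b$.

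\begin{definition}
A rigid point $(y,\alpha)$ of $Y\times\Gm$ is \emph{refined} if
\begin{enumerate}
\item there is a non-zero $e\in D_y^{\varphi^f=\alpha,\,\Gamma_K=1}$, called a \emph{period};
\item $D_y[1/t]$ has a $(\varphi,\Gamma_K)$-stable filtration with graded pieces $\CR(\delta_1)[1/t],\dots,\CR(\delta_n)[1/t]$, where the characters $\delta_j$ of $K^\times$ restrict to $1,\eta_2(y),\dots,\eta_n(y)$ on $\CO_K^\times$.
\end{enumerate}
A \emph{refined family} is a space $X$, finite over some $Y\times\Gm^k$, with a function $\alpha\in\CO(X)^\times$, such that $(y(x),\alpha(x))$ is refined for every rigid $x\in X$.
\end{definition}

After applying a power of $\varphi$, we assume that $e$ is non-zero on the factor containing $A$. For $n=2$, condition (2) follows from (1) if $\det V_y$ restricts to $\eta_2(y)$, by \cite[Corollary~6.2.9]{KPX}.

\begin{theorem}\label{thm:theta}
There are a closed subset $\CS\subset Y$ and a continuous map $\theta\colon\CS\to\BS$ such that, for every refined point $(y,\alpha)$ with period $e$, we have $y\in\CS$ and $\theta(y)=[\deg e,0]$.
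\end{theorem}

\begin{corollary}\label{cor:local}
Let $X$ be a refined family. The degree of the period extends to a continuous function $m\colon X\to\BR$ with $\theta(y(x))=[m(x),0]$. On any subset of $X$, the function $\log|\alpha|$ is bounded if and only if $m$ is. Every point of $Y$ has an affinoid neighbourhood $U$ such that $\log|\alpha|$ is bounded on each connected component of $X\times_YU$.
\end{corollary}

\begin{proof}
Rigid points are dense in $X$, so $X$ maps to $\CS$. By Lemma~\ref{lem:slope} the degree is locally bounded, so the closure of its graph in $X\times\BR$ is topologically proper and surjective over $X$. This closure lies in the set where $\theta(y(x))=[m,0]$, which injects into $X$. It is therefore the graph of a continuous function. The inequalities of Lemma~\ref{lem:slope} extend to $X$ by continuity.

Choose $U$ so small that $\theta(U\cap\CS)$ does not surject onto $\BR/\BZ$. Then $m$ omits a coset of $\BZ$ on $X\times_YU$, so it varies by at most $1$ on each connected component.
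\end{proof}

\subsection{Frames}

\begin{definition}
A \emph{frame} at $y\in Y(C)$ consists of sections $s$ of $D_y$ and $s^*$ of $D_y^\vee$ on $A^\circ$, an \emph{exponent} $\xi\in\Zp$, and a continuous $C$-linear operator $\CG$ on $D_y^{A^\circ}$, such that
\[
\langle s,s^*\rangle=1,\quad \gamma s=u^{-\xi}s,\quad \gamma s^*=u^{\xi}s^*,\quad
\CG(\gamma-1)=(\gamma-1)\CG=1-P,
\]
where $Pv=\langle v,s^*\rangle s$, and such that for some constant $c$,
\[
|s|_r\le c,\quad |s^*|_r\le c,\quad |\CG(T^kv_l)|_r\le cr^k\qquad(a<r<b,\ k\in\BZ,\ 1\le l\le M).
\]
We then call the frame \emph{$c$-bounded}.
\end{definition}

The last bound gives $|\CG v|_r\le c|v|_r$. So $\CG$ acts on every closed subannulus, and $c$-bounded frames extend to larger fields. From one frame we get others, namely $(T^ks,T^{-k}s^*,\xi-k,\CG)$ for $k\in\BZ$.

\begin{proposition}\label{prop:frames}
There is a constant $c$ such that every refined point with period $e$ has a $c$-bounded frame in which $\xi\in\BZ$ and $e$ is a scalar multiple of $T^\xi s$.
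\end{proposition}

\begin{proof}
All constants in this proof are independent of the refined point.

\emph{The flag on $A$.} The $i$-th step of the filtration gives a decomposable section of
\[
\textstyle\bigl(\bigwedge^iD_y\otimes D(\eta_2\cdots\eta_i)_y^{-1}\bigr)[1/t]
\]
which is fixed by $\gamma$ and is an eigenvector of $\Phi$. After multiplication by a power of $t$, it extends to $[r_0,1)$. Its zeros on $A$ form a finite $\gamma$-stable set. Since $\gamma t=\chi(\gamma)t$ and $t$ is invertible on $A$, this set is empty. Thus $D_y^A$ has a $\gamma$-stable flag of subbundles with graded pieces $\CO(A),D(\eta_2)^A_y,\dots,D(\eta_n)_y^A$. By acyclicity, $e$ lies in the first step. Invariant functions are constant, so $e$ generates that step.

Put $Q=D_y^A/\CO(A)e$. Then $\gamma-1$ is bijective on $Q$ and on $Q^\vee$. If $\lambda$ is any dual section with $\langle e,\lambda\rangle=1$, then $\gamma\lambda-\lambda\in Q^\vee$, and
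\begin{equation}\label{eq:dual}
e^*=\lambda-(\gamma-1)|_{Q^\vee}^{-1}(\gamma\lambda-\lambda)
\end{equation}
is the unique invariant dual section with $\langle e,e^*\rangle=1$. Let $P$ be the resulting projector, and let $\CG$ be $(\gamma-1)^{-1}$ on $\ker P\cong Q$ and zero on the image of $P$.

\emph{Uniform bounds.} Take a radius $r\notin p^{\BQ}$ in $A$. The completion of $\CO(A)$ for $|\cdot|_r$ is then a field, and we extend scalars to it. Give all subquotients of $D_y$ and $D_y^\vee$ the induced norms. Two norms on a line are proportional, so on each graded piece of $Q$ or $Q^\vee$ the norm of $(\gamma-1)^{-1}$ is at most the acyclicity constant. Since $\gamma$ is uniformly bounded, solving step by step along the flag bounds $(\gamma-1)^{-1}$ uniformly on $Q$ and on $Q^\vee$.

Over this field we may choose $\lambda$ in \eqref{eq:dual} with $|e|_r|\lambda|_r$ uniformly bounded. So $|e|_r|e^*|_r$ is uniformly bounded, and then so are the norms of $P$ and $\CG$. These bounds extend to all radii in $A$ by continuity. As $\langle e,e^*\rangle=1$, we get
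\begin{equation}\label{eq:product}
\log|e|_r+\log|e^*|_r=O(1).
\end{equation}

\emph{Normalization.} Let $\xi\in\BZ$ be a slope of $\log|e|_r$ at $r=\sqrt{ab}$. Choose a scalar $\beta$ such that $s=\beta T^{-\xi}e$ has norm between $1$ and $p$ at this radius, and put $s^*=\beta^{-1}T^{\xi}e^*$. By convexity $|s|_r\ge1$ on $A$, so $|s^*|_r$ is uniformly bounded above by \eqref{eq:product}. The convex function $\log|s^*|_r$ is uniformly bounded below at the midpoint, hence everywhere. By \eqref{eq:product} again, $|s|_r$ is uniformly bounded above.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $(s,s^*,\xi,\CG)$ be a frame. Let $s'$ be a nowhere vanishing section on $A^\circ$ with $\gamma s'=u^{-\xi'}s'$, where $\xi'\in\Zp$. Then $s'=gs$ for a unit $g$, and $\deg s'-\deg s=\xi-\xi'\in\BZ$.
\end{lemma}

\begin{proof}
Put $v=(1-P)s'$. For $k\in\BZ$ we have
\[
T^kv=\CG(\gamma-1)T^kv=\CG\bigl((u^{k-\xi'}-1)T^kv\bigr),
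\]
so $|v|_r\le c|u^{k-\xi'}-1|_r|v|_r$. Letting $k$ tend to $\xi'$ in $\Zp$ gives $v=0$. So $s'=gs$ for a unit $g$ with $\gamma g=u^{\xi-\xi'}g$. It follows that $\nabla g/g=(\xi-\xi')\nabla T/T$, that is, $dg/g=(\xi-\xi')\,dT/T$. The residue of $dg/g$ is the integer slope of $\log|g|_r$, which proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:theta}}
Take $c$ from Proposition~\ref{prop:frames}. Let $\CS$ be the set of $y\in Y$ that have a $c$-bounded frame over some extension of their residue field, and put
\[
\theta(y)=[\deg s,\xi].
\]
Two extensions embed in a common one, so $\theta$ is well defined by Lemma~\ref{lem:unique}. At a refined point, $\theta(y)=[\deg e-\xi,\xi]=[\deg e,0]$.

Let $y_i\in\CS$ converge to $y\in Y$ along an ultrafilter, with frames $(s_i,s_i^*,\xi_i,\CG_i)$ over fields $C_i$. We must show that $y\in\CS$ and $\theta(y_i)\to\theta(y)$.

Let $C$ be the completion of the ring of bounded families in $\prod C_i$ modulo those tending to $0$. This is a valued field, and the induced map $\CO(Y)\to C$ lies over $y$. A uniformly bounded family of functions $g_i$ on $A^\circ$ has a coefficientwise limit $g$ over $C$. For $a<r<b$ the tails of the Laurent series are uniformly small at radius $r$. So $|g|_r=\lim|g_i|_r$, and taking limits commutes with products and with $\gamma$. The specializations at $y_i$ of a function on $Y\times A$ tend to its specialization at $y$.

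Define $s$, $s^*$ and $\CG(T^kv_l)$ as such limits, and put $\xi=\lim\xi_i\in\Zp$. Since $|u-1|<1$ on $A$, the functions $u^{\xi_i}$ tend uniformly to $u^\xi$. All the identities and bounds pass to the limit, so we obtain a $c$-bounded frame at $y$. Finally $\deg s=\lim\deg s_i$. \qed

\section{Two-dimensional representations of $G_{\Qp}$}\label{sec:Qp}

\subsection{The setup and goal}
Keep the notation of Section~\ref{sec:deg}, with $K=\Qp$, $T=\pi$ and $n=2$. Take $r_0$ so close to $1$ that Lemma~\ref{lem:herr} applies to all twists of $D$ and $D^\vee$ by characters of $\Delta$. We also require that along each circle of zeros of $t$ in $[r_0,1)$, the fibre of $D$ is the Sen module of the corresponding level, on which the stabilizer of the zeros acts through the exponential of the Sen operator.

\begin{theorem}\label{thm:Qp}
Suppose that $0$ is a Sen weight of $V$ at every point of $Y$, and that $A$ and $\varphi(A)$ are acyclic over $Y$. Then $\log|\alpha|$ is bounded on each connected component of every refined family.
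\end{theorem}

We replace $\CS$ by its intersection with the analogous set for $\varphi(A)$. It is still closed and contains all refined points.

\subsection{Frames of exponent zero}

\begin{lemma}\label{lem:zero}
Let $(s,s^*,0,\CG)$ be a frame at $y$, and let $A'\subset A^\circ$ be a closed annulus. The $\gamma$-invariant sections of $D_y$ and of $D_y^\vee$ on $A'$ are spanned by $s$ and by $s^*$. The continuous $\gamma$-invariant linear forms on $D_y^{A'}$ are spanned by $v\mapsto\Res\langle v,s^*\rangle\,dt/t$.
\end{lemma}

\begin{proof}
Invariant sections are killed by $1-P$, and invariant functions are constant. An invariant linear form kills $\ker P$, and its restriction to $\CO(A')s$ kills the image of $\nabla$. Since $\nabla g\cdot dt/t=dg$ and $dt/t$ generates the differentials, it is a multiple of the residue. The residue is invariant because $dt/t$ is. Finally, an invariant dual section $v^*$ is determined by the invariant form $v\mapsto\Res\langle v,v^*\rangle\,dt/t$.
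\end{proof}

\begin{proposition}\label{prop:dichotomy}
Let $(s,s^*,0,\CG)$ be a frame at a point $y$ lying over $\CS$. Then $s$ or $s^*$ extends to an eigenvector of $\varphi$ on $[r_0,1)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:zero}, $\Delta$ acts on $s$ and $s^*$ by inverse characters. After a twist we may assume that both are $\Gamma$-invariant. Choose $A'\subset A^\circ$, and let $A''$ and $B$ be as in Section~\ref{sec:herr}. Applying Lemma~\ref{lem:unique} to $\varphi(s)$ shows that there is a frame of exponent $0$ on $\varphi(A)$. So Lemma~\ref{lem:zero} holds on $A''$, with the sections $\varphi(s)$ and $\varphi(s^*)$.

We have two continuous $\Gamma$-invariant linear forms on $D_y^B$,
\[
\ell_1(v)=\Res_{A'}\langle v,s^*\rangle\frac{dt}t,\qquad
\ell_2(v)=\Res_{A''}\langle v,\varphi(s^*)\rangle\frac{dt}t .
\]
The annulus $B$ contains a circle of zeros of $t$, and $0$ is a Sen weight. So there is also a non-zero $\Gamma$-invariant form $\ell_3$ that factors through $D_y^B/tD_y^B$.

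\emph{Suppose that $\ell_1,\ell_2,\ell_3$ are dependent.} Then $\beta_1\ell_1=\beta_2\ell_2$ on $tD_y^B$ for some $(\beta_1,\beta_2)\ne0$. Thus
\[
\Res_{A'}\langle v,\beta_1s^*\rangle\,dt=\Res_{A''}\langle v,\beta_2\varphi(s^*)\rangle\,dt\qquad(v\in D_y^B).
\]
In a basis of the free module $D_y^B$, this says that $\beta_1s^*$ and $\beta_2\varphi(s^*)$ have the same Laurent coefficients. They are therefore restrictions of one non-zero section on $B$. Hence $\beta_1\beta_2\ne0$, and this section is an eigenvector of $\varphi$.

\emph{Suppose that $\ell_1,\ell_2,\ell_3$ are independent.} Write $H^i(B)$ and $H^i(A'')$ for the cohomology of $\gamma-1$ on the $\Delta$-invariant sections. We claim that $H^0(B)\ne0$. Granting this, a non-zero invariant section on $B$ restricts to non-zero multiples of $s$ on $A'$ and of $\varphi(s)$ on $A''$, so it is the required eigenvector.

Assume $H^0(B)=0$. Let $H^i$ be the cohomology of $\mathcal C_{y,1}$, and put $h=\dim H^2$. Then $H^0=0$, so $\dim H^1=2+h$ by Lemma~\ref{lem:herr}. There is an exact sequence
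\[
0\to H^0(A'')\to H^1\to H^1(B)\xrightarrow{\ \varphi-1\ }H^1(A'')\to H^2\to0 .
\]
Since $H^0(A'')$ is a line, the map $\varphi-1$ in this sequence has a kernel of dimension $1+h$ and a cokernel of dimension $h$.

Let $I(B)$ and $I(A'')$ be the spaces of continuous $\Gamma$-invariant linear forms. The last differential of $\mathcal C_{y,1}$ has finite-dimensional cokernel, so it has closed image and is open onto it. Two things follow. First, a form in $I(B)$ that kills $\ker(\varphi-1)\subset H^1(B)$ is the pullback of a form in $I(A'')$. Second, the pullback map $I(A'')\to I(B)$ has a kernel of dimension $h$. As $\dim I(A'')=1$, we get
\[
\dim I(B)\le(1-h)+(1+h)=2 .
\]
This contradicts the independence of $\ell_1,\ell_2,\ell_3$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Qp}}
\emph{The ordinary locus.} Let $X^+$ (resp.\ $X^-$) be the locus of $(y,\alpha)\in Y\times\Gm$ where $D_y$ (resp.\ $D_y^\vee$) has a non-zero $\gamma$-invariant section on which $\varphi$ acts by $\alpha$. Both are Zariski closed, by Lemma~\ref{lem:herr} applied to the twists by characters of $\Delta$.

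At a rigid point of $X^+$, the module $D_y$ is \'etale and receives a non-zero map from some $\CR(\delta)$ with $\delta(p)=\alpha$. Its saturated submodules of rank one have non-negative slope. So $|\alpha|\le1$, and if $|\alpha|=1$ then $\delta$ is a subcharacter of $V_y$. In that case $\alpha$ is an eigenvalue on $V_y$ of a fixed element $g\in G_{\Qp}$. By continuity, there is $k\geq1$ such that all eigenvalues of $g^k-1$ on all $V_y$ have absolute value at most $|p|$.

By density of rigid points, $|\alpha|\le1$ on $X^+$, and likewise on $X^-$. For the same reason $|\alpha^k-1|\le|p|$ on $X^+\cap\{|\alpha|=1\}$. So this closed subset equals $X^+\cap\{|\alpha^k-1|<1\}$, and it is open. We obtain a partition $X^+=X^+_{=1}\sqcup X^+_{<1}$ into closed subsets, according to $|\alpha|$.

\emph{The fibre of exponent zero.} Put
\[
\widetilde\CS=\{(y,m,\xi)\in\CS\times\BR\times\Zp:\theta(y)=[m,\xi]\},\qquad Z=\widetilde\CS\cap\{\xi=0\}.
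\]
The function $m$ is proper on $\widetilde\CS$. Each $(y,m,0)\in Z$ has a frame $(s,s^*,0,\CG)$ with $\deg s=m$. It comes from a $c$-bounded frame, so $\deg s^*=-m+O(1)$.

Let $Z^+\subset Z$ be the set where $y$ lies in the image of $X^+_{<1}$. Let $Z^-\subset Z$ be the set where $y$ lies in the image of $X^+_{=1}\cup X^-$. By Proposition~\ref{prop:dichotomy}, $Z=Z^+\cup Z^-$.

By Lemma~\ref{lem:zero}, the eigenvectors in question are multiples of $s$ or $s^*$, so their eigenvalues are unique. If both $s$ and $s^*$ extend, then their eigenvalues are inverse to each other because $\langle s,s^*\rangle=1$, and so both have absolute value $1$. Hence $Z^+\cap Z^-=\emptyset$.

Apply Lemma~\ref{lem:slope} to $D$ and to $D^\vee$. It gives a constant $m_0>0$ with
\[
m\ge-m_0\ \text{ on }Z^+,\qquad m\le m_0\ \text{ on }Z^- .
\]
It also shows that where $m$ is bounded, only compact parts of $X^\pm$ contribute. So $Z^+$ and $Z^-$ are closed.

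\emph{The barrier.} The sets $Z^+\cup\{m\ge m_0+1\}$ and $Z^-\cup\{m\le-m_0-1\}$ are closed and disjoint in the normal space $\widetilde\CS$. Choose disjoint open neighbourhoods $N^+$ and $N^-$ of them. The complement of $N^+\cup N^-$ is compact and does not meet $Z$. So for some $j$ it does not meet
\[
\widetilde\CS_j=\widetilde\CS\cap\{\xi\in p^j\Zp\}.
\]
Thus no connected subset of $\widetilde\CS_j$ meets both $\{m\ge m_0+1\}$ and $\{m\le-m_0-1\}$. But $\widetilde\CS_j$ is stable under $(y,m,\xi)\mapsto(y,m\pm p^j,\xi\mp p^j)$. Hence $m$ varies by at most $p^j+2m_0+2$ on every connected subset of $\widetilde\CS_j$.

A refined family maps continuously to $\widetilde\CS_j$ by $x\mapsto(y(x),m(x),0)$, and Corollary~\ref{cor:local} finishes the proof. \qed

\section{Galois representations on the Hilbert eigenvariety}\label{sec:global}

\subsection{Refined families}\label{sec:input}
We use the following facts from \cite[Theorem~5.1]{AIP} and \cite[\S\S6--7]{Zhu}.
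\begin{itemize}
\item The weight and $U_p$ define a finite map $\CE\to\CW\times\Gm$.
\item Classical points of Iwahori level and cohomological weight are Zariski dense in $\CE$.
\item $\CE$ is reduced and carries an odd two-dimensional pseudo-character of $G_F$, unramified outside $Np\infty$. We write $\rho_x$ for the semisimple representation at a rigid point $x$.
\item For $\fp\mid p$ there is $\alpha_\fp\in\CO(\CE)^\times$ such that $\rho_x|_{G_{F_\fp}}\otimes\nu_\fp^{-1}$ has a Sen weight $0$ at every embedding, and has a period with eigenvalue $\alpha_\fp(x)$ \cite[Theorem~7.3 and Proposition~7.4]{Zhu}.
\item $U_p$ is the product of a unit on $\CW$ and a monomial in the $\alpha_\fp$.
\end{itemize}
On $\CO_{F_\fp}^\times$, the determinant of $\rho_x|_{G_{F_\fp}}\otimes\nu_\fp^{-1}$ is a character $\eta_\fp$ equal to $\kappa_\fp^{\pm1}$ times a fixed algebraic character, the sign depending on conventions. This holds at classical points, where the determinant is crystalline, and so everywhere by density. Thus $\eta_\fp$ is regular exactly when $\kappa_\fp$ is.

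\subsection{Boundedness}
Suppose that $p$ splits completely in $F$, and fix an affinoid $\Omega_0\subset\CW$. Choose a totally real quadratic extension $F'/F$ in which $p$ still splits completely. Let $\fX'$ be the space of two-dimensional pseudo-characters of $G_{F'}$ unramified outside $Np\infty$. It is the disjoint union of the generic fibres of the pseudo-deformation rings \cite{Che}. The idea of the next lemma is due to Pan \cite{Pan}.

\begin{lemma}\label{lem:bounded}
The image of $\CE\times_\CW\Omega_0$ in $\fX'$ lies in an affinoid.
\end{lemma}

\begin{proof}
Take the quaternion algebra over $F'$ ramified exactly at infinity. Let $\CE'$ be its eigenvariety \cite[Part~III]{Buz}, of a tame level deep enough to receive the base changes of all the classical points above. Let $\BT$ be the $\CO_L$-algebra of unramified Hecke operators away from $p$. Traces and determinants of Frobenius elements define a map $\BT\to\CO(\fX')$.

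For $H\in\BT$, the weight, $U_p$ and $H$ define a finite map on $\CE'$, so its image is Zariski closed. The corresponding map on $\CE$ sends classical points into this image, by base change and the Jacquet--Langlands correspondence. By density it sends all points there. So for rigid $x$ over $\Omega_0$, the value $H(x)$ is an eigenvalue of $H$ on a fibre of the Banach module $S$ of overconvergent quaternionic forms over $\Omega_0$.

Elements of $S$ are functions on the adelic quotient with values in a module $\mathcal A$ of analytic functions of a fixed radius. An open subgroup of the level at $p$ acts trivially on $\mathcal A^\circ/\varpi$, where $\circ$ denotes the unit ball. So $S^\circ/\varpi$ embeds Hecke-equivariantly in the $\mathcal A^\circ/\varpi$-valued functions on a finite double coset space. It is therefore killed by an ideal $\mathfrak a\subset\BT$ of finite index, and $|H(x)|\le|\varpi|$ for $H\in\mathfrak a$.

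In particular, only finitely many residual pseudo-characters occur. The pseudo-deformation ring of each is noetherian, and $\BT$ has dense image in it by the Chebotarev theorem. Choose $H_1,\dots,H_l\in\BT$ generating its maximal ideal. For some $k\geq1$ all the $H_i^k(1-H_i^k)$ lie in $\mathfrak a$. So $|H_i(x)|^k\le|\varpi|$ for those $x$ with this residual pseudo-character, and these inequalities define an affinoid.
\end{proof}

\subsection{From pseudo-characters to representations}
Fix a complex conjugation $\sigma\in G_{F'}$. By Lemma~\ref{lem:bounded}, $\CE\times_\CW\Omega_0$ maps to an affinoid $Y_0\subset\fX'\times\Omega_0$ on which $\sigma$ has trace $0$.

\begin{lemma}\label{lem:realize}
There is an affinoid $Y$ over $Y_0$ carrying a family of representations of $G_{F'}$ with the given pseudo-character, such that for every geometric point $y$ of $Y_0$:
\begin{enumerate}
\item the semisimple representation attached to $y$ occurs in the fibre $Y_y$;
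\item every Zariski closed subset of $Y_y$ that is a union of isomorphism classes of representations is connected.
\end{enumerate}
\end{lemma}

\begin{proof}
The universal Cayley--Hamilton algebra is finite over the pseudo-deformation ring, and $G_{F'}$ maps to it continuously \cite[\S3]{WE}. Over $\CO(Y_0)$, the idempotents $(1\pm\sigma)/2$ make it a generalized matrix algebra \cite[\S1.3]{BeCh}. Its off-diagonal entries are finite modules $M_1,M_2$, with a product $M_1\times M_2\to\CO(Y_0)$. Its representations sending $\sigma$ to $\mathrm{diag}(1,-1)$ are the pairs of linear forms $(b_1,b_2)$ on $M_1,M_2$ compatible with this product. Diagonal conjugation acts by $(b_1,b_2)\mapsto(\lambda b_1,\lambda^{-1}b_2)$.

Fix generators of $M_1$ and $M_2$ whose products have absolute value at most $1$. Let $Y$ be the locus where $b_1$ and $b_2$ have absolute value at most $1$ on these generators. If $y$ is irreducible, then $Y_y$ is a non-empty closed annulus or circle inside one orbit. If $y$ is reducible, then $b_1=0$ or $b_2=0$ at each point of $Y_y$, and the origin is semisimple. Each point is then joined to the origin by a disc whose non-zero points lie in one orbit. Both assertions follow.
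\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

We use one observation throughout. Let $X$ be finite over $U\times\Gm^k$, with $U$ affinoid. Suppose that the coordinates of $\Gm^k$ are bounded above and below in absolute value on a connected component of $X$. Then this component is affinoid, and it is finite over $U\times(\mathbb P^1)^k$, hence proper over $U$. So it is finite over $U$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $w$ be regular, let $\Omega_0$ be an affinoid neighbourhood of $w$, and take $Y\to Y_0$ from Lemma~\ref{lem:realize}. Fix $\fp\mid p$. Since $\fp$ splits in $F'$, restriction to a prime above $\fp$ and twisting by $\nu_\fp^{-1}$ give a family $V$ of representations of $G_{\Qp}$ on $Y$. Choose $r_0$ for $V$ as in Section~\ref{sec:Qp}. By Proposition~\ref{prop:acyclic}, there are an affinoid neighbourhood $\Omega\subset\Omega_0$ of $w$ and an annulus $A$ such that $A$ and $\varphi(A)$ are acyclic for $\eta_\fp$ over $\Omega$. We may take the same $\Omega$ for all $\fp$. Put $\CE_\Omega=\CE\times_\CW\Omega$.

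Let $X\subset\CE_\Omega\times_{Y_0}Y$ be the reduced locus where $V$ has a period with eigenvalue $\alpha_\fp$. It is Zariski closed by Lemma~\ref{lem:herr}. Determinants and Sen weights depend only on the semisimplification. So $X$ is a refined family over the closed subspace of $Y\times_{\Omega_0}\Omega$ on which $0$ is a Sen weight. By Theorem~\ref{thm:Qp}, $\log|\alpha_\fp|$ is bounded on each connected component of $X$.

The map $X\to\CE_\Omega$ is topologically proper. By Section~\ref{sec:input} and Lemma~\ref{lem:realize}(1), its image contains all rigid points, so it is surjective. Its fibres are connected by Lemma~\ref{lem:realize}(2). Hence the preimage of a connected component of $\CE_\Omega$ is connected, and $\log|\alpha_\fp|$ is bounded on that component. This holds for every $\fp$, so $\log|U_p|$ is bounded there too, and the component is finite over $\Omega$.
\end{proof}

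\begin{proof}[Proof of Theorem~\ref{thm:B}]
(1) Let $Y$ be an affinoid neighbourhood of the given point. For $\fp\mid p$, restrict the universal deformation to $G_{F_\fp}$ and twist it by $\nu_\fp^{-1}$. By Section~\ref{sec:input}, the preimage of $Y$ in $\CE_{\bar\rho}$, with the function $\alpha_\fp$, is a refined family. Proposition~\ref{prop:acyclic} gives an acyclic annulus after shrinking $Y$. Applying Corollary~\ref{cor:local} for each $\fp$, we find a neighbourhood $U$ such that $\log|U_p|$ is bounded on each connected component of the preimage of $U$.

(2) Let $(r,\delta_1,\dots,\delta_n)$ be the universal point of $\Xtri(\bar r)$. For each $i$, consider the family $\bigwedge^ir\otimes(\eta_1\cdots\eta_i)^{-1}$ and the function $\alpha_i=(\delta_1\cdots\delta_i)(p)$. There is a period with eigenvalue $\alpha_i$ on a Zariski dense set by the definition of $\Xtri(\bar r)$, hence everywhere by Lemma~\ref{lem:herr}.

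By \cite[Theorem~6.3.13]{KPX}, at each rigid point $r$ is trianguline, with parameters that differ from the $\delta_j$ by algebraic characters. This difference disappears on inverting $t$. So the $i$-th exterior power gives a refined family, whose characters are those listed in the theorem. Proposition~\ref{prop:acyclic} and Corollary~\ref{cor:local} give a neighbourhood over which every $\log|\alpha_i|$ is bounded on each connected component.
\end{proof}

\end{document}
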